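# Exponential Enhancement of Charge and Spin Currents in the Disordered Hubbard Ring at Weak Repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Hubbard ring with independent random site energies and study the flux dependence of its exact ground state energy. For every filling and every strength of the disorder, we prove that a sufficiently weak repulsion $U$ raises both the charge and the spin stiffness by a factor exponential in the length $L$ of the ring. The free stiffness decays at the rate $\gamma$, the Lyapunov exponent at the Fermi energy. The interacting stiffnesses decay at a rate no larger than $\gamma-\kappa U\ln(1/U)+O(U\sqrt{\ln(1/U)})$, where $\kappa>0$ is the density of states weighted by the inverse participation ratio. The result holds for almost every sample, at fixed $U$ as $L\to\infty$, and extends to finite flux. At strong disorder it covers repulsions much larger than the hopping amplitude.

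## I. Introduction

Early measurements on small metal rings [1] found persistent currents well above the free-electron prediction. This raised the question whether repulsion between the electrons can offset the effect of disorder.

For the Hubbard ring, Giamarchi and Shastry [2] answered in the affirmative with a renormalization group (RG) calculation. First-order perturbation theory in $U$ supports their answer [3]. Römer and Punnoose [4] started the RG flow from the Bethe Ansatz parameters of the clean ring. They found that the interacting charge stiffness overtakes the free one beyond a crossover length, and that the spin stiffness does so only for small $U$.

Later work suggests that the localization length itself grows with a moderate repulsion. The evidence comes from density matrix renormalization on finite rings [5], from a screened one-particle model built on the atomic limit [6], and from variational calculations [7]. These methods do not control the exact ground state at fixed $U$ as $L\to\infty$. In particular, the RG flow leaves its range of validity at the localization length, and the expansion in $U$ is not uniform in $L$. Rigorous localization results exist within Hartree-Fock theory [8], but we know of no earlier proof of the enhancement for the full model at arbitrary disorder.

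In this paper we give such a proof. We show that the enhancement persists at all large lengths and is exponential in $L$. We also show that the gain in the decay rate is at least of order $U\ln(1/U)$, so that it cannot be expanded in powers of $U$.

The physical mechanism is static screening, as in Ref. [6]. An occupied localized level $\epsilon$ is pushed towards the Fermi energy $E_F$ by its own Hartree energy. In the Thouless formula this shift has weight $1/|E_F-\epsilon|$, and the sum over levels is logarithmic.

To turn this picture into a proof, we use the relation between stiffness and world-line winding [9] and the imaginary vector potential of Hatano and Nelson [10]. The latter has also been used to define many-body localization lengths [11]. Our main step is an inequality that bounds the real-flux response of the interacting ring by the imaginary-flux response of a free ring.

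In Sec. II we define the currents and state the result. Section III contains the one-particle estimates. In Sec. IV we include the interaction and complete the proof. We discuss the result and its limits in Sec. V.

## II. Persistent currents and stiffness of the disordered ring

The Hamiltonian is

$$
H=-t\sum_{j,\sigma}\left(e^{i\Phi_\sigma/L}c^\dagger_{j+1,\sigma}c_{j,\sigma}+\text{h.c.}\right)+\sum_{j,\sigma}V_jn_{j\sigma}+U\sum_jn_{j\uparrow}n_{j\downarrow},\qquad t>0. \tag{1}
$$

As in Ref. [4], we take $N_\uparrow=N_\downarrow=M$ odd. We let $2M/L\to n\in(0,2)$.

The $V_j$ are independent, with a common density $p$ that is strictly positive, is Lipschitz continuous and has a finite first moment. A Gaussian of any width is an example. We fix an energy $W$ such that

$$
p\le 1/W,\qquad |p'|\le 1/W^2 .
$$

Disorder averages are denoted by $\mathbb E$.

Let $E_U(\Phi_\uparrow,\Phi_\downarrow)$ be the ground state energy, and let $\Delta E_U=E_U(\Phi_\uparrow,\Phi_\downarrow)-E_U(0,0)$. A charge flux is $\Phi_\uparrow=\Phi_\downarrow=\Phi_c$, and a spin flux is $\Phi_\uparrow=-\Phi_\downarrow=\Phi_s/2$. The currents and stiffnesses are

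$$
J_r=L\frac{\partial E_U}{\partial\Phi_r},\qquad D_r(U)=\frac L2\frac{\partial^2E_U}{\partial\Phi_r^2}\Big|_{\Phi_r=0},\qquad r=c,s .
$$

The result involves the one-particle Hamiltonian $h$ of the infinite chain. Let $\rho$ be its density of states. Define $E_F$ by $\int_{-\infty}^{E_F}\rho=n/2$, and let $\gamma>0$ be the Lyapunov exponent at $E_F$.

Given an energy $E$ and all $V_j$ with $j\ne0$, there is almost surely exactly one value $V^*(E)$ of $V_0$ for which $E$ is an eigenvalue of $h$. Let $w(E)=\varphi(0)^2$ for the normalized eigenfunction $\varphi$. We define

$$
\kappa=\mathbb E\big[w(E_F)\,p(V^*(E_F))\big],\qquad \theta=W\inf_{|E-E_F|\le W}\rho(E). \tag{2}
$$

We show in Sec. III A that both are positive. The same average without the factor $w$ is $\rho(E_F)$. Thus $\kappa/\rho(E_F)$ can be read as the mean of $\sum_j\varphi(j)^4$ at the Fermi level.

**Theorem.** *There are absolute constants $c,C>0$ such that the following holds almost surely.*

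*(a) For every $g<\gamma$, all large $L$ and all fluxes,*

$$
|\partial E_0/\partial\Phi_\sigma|\le e^{-gL}|\sin\Phi_\sigma| . \tag{3}
$$

*(b) Let $0<U\le c\,\theta W$, put $\lambda=\ln(W/U)$, and define*

$$
\Gamma(U)=\gamma-\kappa U\lambda+C\,\frac UW\sqrt{\lambda/\theta}. \tag{4}
$$

*For every $g>\max\{\Gamma(U),0\}$, all large $L$ and all fluxes,*

$$
\Delta E_U\ge e^{-gL}\max_\sigma\sin^2(\Phi_\sigma/2). \tag{5}
$$

**Corollary.** *For every $t$, $p$ and $n$ there is $U_0>0$ such that, for $0<U<U_0$, almost surely for all large $L$,*

$$
D_r(U)\ge \exp\!\Big[\tfrac12\kappa\,U\ln(W/U)\,L\Big]\,D_r(0),\qquad r=c,s. \tag{6}
$$

*The same factor applies to $\Delta E$ at every flux and to the amplitude $\sup_{\Phi_r}|J_r|$. For fixed $p$ and $n$, one value of $U_0$ works for all sufficiently small $t$.*

Below, $C$ denotes absolute constants. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $L\to\infty$. They may depend on $t,p,n,U,g$ and the sample, but not on the flux.

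## III. The ring without interaction

We use three standard facts about the Anderson chain [12, 13].

1. For each real $E$ the Lyapunov exponent is positive. Almost surely, $h\varphi=E\varphi$ has a nonzero exponentially decaying solution on each half-line (Furstenberg, Oseledets).
2. The exponent equals $\gamma(E)$, where $\gamma(z)=\int\ln|z-E'|\,\rho(E')\,dE'-\ln t$ (Thouless).
3. For a ring or segment of $L$ sites, the mean number of levels in an interval $I$ is at most $L|I|/W$ (Wegner). The probability of two or more levels in $I$ is at most $C(L|I|/W)^2$ (Minami).

### A. The local Green function

For $\operatorname{Im}z>0$ we have

$$
G(z)=\langle0|(z-h)^{-1}|0\rangle=\frac1{\zeta(z)-V_0},\qquad \zeta(z)=z-t^2G_1-t^2G_{-1}=z+\int\frac{d\sigma(E')}{E'-z}.
$$

Here $G_{\pm j}=(z-V_{\pm j}-t^2G_{\pm(j+1)})^{-1}$ are the half-line Green functions. The measure $\sigma$ is positive and independent of $V_0$.

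The decaying solutions in fact 1 are almost surely nonzero at any given site, since the $V_j$ have a density. Hence at a fixed real $E$, almost surely,

$$
V^*=\zeta(E),\qquad \frac1w=1+\int\frac{d\sigma(E')}{(E'-E)^2}=1+\sum_\pm\sum_{j\ge1}\prod_{i=1}^jt^2G_{\pm i}^2<\infty. \tag{7}
$$

In particular $\kappa>0$.

As a function of $V_0$, the quantity $-\operatorname{Im}G/\pi$ is a Poisson kernel. It follows that $\rho(E)=\mathbb E\,p(V^*(E))\le1/W$. Likewise $\kappa\le1/W$.

Each event $|G_{\pm1}(E)|>8/W$ has probability at most $1/4$. Therefore

$$
\rho(E)\ge\tfrac12\min\{p(V):|V-E|\le16t^2/W\}, \tag{8}
$$

and $0<\theta\le1/2$.

Now write $\zeta(z)=a+ib$ and $k(s)=s/(s^2+b^2)$. For any function $0\le f\le1$,

$$
\int p(V_0)f(V_0)\operatorname{Re}G\,dV_0=\int_0^\infty p(a-s)\,[f(a-s)-f(a+s)]\,k(s)\,ds+r . \tag{9}
$$

The remainder obeys $|r|\le\int_0^\infty|p(a-s)-p(a+s)|\,ds/s\le3/W$, as one sees by splitting the integral at $s=W$.

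Taking $f=1$ gives $|\mathbb E\operatorname{Re}G|\le3/W$, and the Poisson kernel gives $|\mathbb E\operatorname{Im}G|\le\pi/W$. Since $|\nabla\gamma(z)|=|\mathbb EG(z)|$, we obtain

$$
|\gamma(z)-\gamma|\le5|z-E_F|/W. \tag{10}
$$

### B. The screening logarithm

Let $\bar n=\langle0|\mathbf 1(h<E_F)|0\rangle$ be the free density per spin at the origin, and put $A(z)=\mathbb E[\bar n\operatorname{Re}G(z)]$.

**Lemma 1.** *If $z=\mu+iy$ with $|\mu-E_F|\le\omega$ and $\omega\le y\le2\omega$, then*

$$
A(z)\ge\kappa\ln(W/\omega)-9/W .
$$

*Proof.* Fix the $V_j$ with $j\ne0$, and evaluate $V^*$ and $w$ at $E_F$. Let $\nu$ be the spectral measure of site $0$. For a smooth nonincreasing $f$ with compactly supported derivative,

$$
\frac{d}{dV_0}\langle0|f(h)|0\rangle=\iint\frac{f(E)-f(E')}{E-E'}\,d\nu(E)\,d\nu(E')\le0 .
$$

By taking limits, both $\nu((-\infty,E_F))$ and $\nu((-\infty,E_F])$ are nonincreasing in $V_0$. At $V_0=V^*$ they differ by $w$. Thus $\bar n(V_0)$ is nonincreasing, and

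$$
\bar n(V)-\bar n(V')\ge w\qquad\text{for } V<V^*<V'.
$$

For real $E'$ we have $|E'-E_F|\le|E'-z|+3\omega\le4|E'-z|$. Equation (7) then gives

$$
|\zeta(z)-V^*|\le s_0:=12\omega/w .
$$

Use Eq. (9) with $f=\bar n$. The integrand on the right is nonnegative. For $s>s_0$ it is at least $w\,[p(V^*)-2s/W^2]\,k(s)$. Since $b\le s_0$, integration over $s_0<s<W$ bounds the integral below by

$$
w\,p(V^*)\ln(W/s_0)-3/W .
$$

This bound is trivially true if $s_0\ge W$. Finally, use $w\ln(12/w)<3$ and average over the remaining $V_j$. ∎

### C. Real and imaginary flux

Let $h_L$ be the one-particle Hamiltonian of the ring at zero flux, with levels $\epsilon_1\le\epsilon_2\le\cdots$. Put

$$
\bar n_j=\langle j|\mathbf 1(h_L<E_F)|j\rangle,\qquad P(z)=\det(z-h_L).
$$

Almost surely $\sum_j|V_j|=O(L)$, the level density converges weakly to $\rho$, and

$$
\frac1L\ln|P(z)|\to\gamma(z)+\ln t,\qquad \frac1L\sum_j\bar n_j\operatorname{Re}\langle j|(z-h_L)^{-1}|j\rangle\to A(z). \tag{11}
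$$

These limits follow from the ergodic theorem and the exponential locality of resolvents. The step function in $\bar n_j$ may be replaced by continuous approximations because $\rho$ is bounded. By equicontinuity, the limits are uniform on compact subsets of the upper half-plane. From now on we fix a sample with these properties.

Let $h_{u,g}$ have site energies $V_j+u_j$, with $0\le u_j\le U$, and forward and backward hopping $-te^{g}$ and $-te^{-g}$. A real flux corresponds to $g=i\Phi/L$. Let $\hat h_{u,g}$ be the corresponding $M$-fermion operator. We write $e_u(g)$ for the sum of the $M$ smallest real parts of the eigenvalues $z_\alpha$ of $h_{u,g}$.

Let $\epsilon^u_\alpha$ and $P_u$ be the levels and the characteristic polynomial at $g=0$. Only the two cycles around the ring depend on $g$, so

$$
\det(z-h_{u,g})=P_u(z)-(-1)^L\delta_g,\qquad \delta_g=2t^L(\cosh gL-1).
$$

The trace is independent of $g$. We also have $\int\ln|(a+iy)/(a'+iy)|\,dy=\pi(|a|-|a'|)$ for real $a,a'$. Hence, for every real $\mu$,

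$$
\sum_\alpha(\mu-\operatorname{Re}z_\alpha)_+-\sum_\alpha(\mu-\epsilon_\alpha^u)_+=\frac1{2\pi}\int_{-\infty}^\infty\ln\left|1-\frac{(-1)^L\delta_g}{P_u(\mu+iy)}\right|dy. \tag{12}
$$

*Proof of part (a).* Take $u=0$ and $\mu=(\epsilon_M+\epsilon_{M+1})/2$, so that $\mu\to E_F$. We first bound $|P(\mu)|$ from below.

Minami's estimate and the Borel-Cantelli lemma show that, for large $L$, all level spacings within distance $W$ of $E_F$ exceed $L^{-4}$.

Next, cut the ring into segments of length about $\sqrt L$. This changes any level count by $O(\sqrt L)$ and makes it a sum of independent terms. We apply Wegner's estimate, Hoeffding's inequality, and a union bound over intervals with endpoints on a grid of spacing $W/L$. Almost surely, every interval $I$ in this energy range then contains at most $L|I|/W+O(L^{0.9})$ levels.

For small fixed $s>0$, these two facts give

$$
\sum_\alpha\big(\ln(s/|\mu-\epsilon_\alpha|)\big)_+\le2sL/W+o(L).
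$$

On the other hand, $L^{-1}\sum_\alpha\ln\max\{|\mu-\epsilon_\alpha|,s\}$ converges to a limit that is at least $\gamma+\ln t$. Letting $s\to0$ yields

$$
|P(\mu)|\ge t^Le^{\gamma L-o(L)}.
$$

For real flux $|\delta_g|\le4t^L$, so no level crosses $\mu$. The left side of Eq. (12) is then $e_0(0)-e_0(i\Phi/L)$.

At least two levels lie within $W$ of $\mu$, so $|P(\mu+iy)|\ge|P(\mu)|(1+y^2/W^2)$. Differentiating Eq. (12) gives

$$
|\partial_\Phi e_0|\le2Wt^L|\sin\Phi|/|P(\mu)| .
$$

This proves Eq. (3). ∎

**Lemma 2.** *Fix a real $g>0$, and let $\mu$ be the $M$-th smallest of the numbers $\operatorname{Re}z_\alpha$. Then*

$$
e_u(0)-e_u(g)\ge R+\frac1\pi\int_0^\infty\big(\ln\delta_g-\ln|P_u(\mu+iy)|\big)_+dy-O(\ln L), \tag{13}
$$

*where $R=\sum_{\alpha\le M}(\epsilon^u_\alpha-\mu)_++\sum_{\alpha>M}(\mu-\epsilon_\alpha^u)_+$.*

*Proof.* With this choice of $\mu$, the difference $e_u(0)-e_u(g)$ equals $R$ plus the left side of Eq. (12). Put $f(y)=\ln|P_u(\mu+iy)/\delta_g|$, an even function. The integrand in Eq. (12) is at least

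$$
\ln|1-e^{-f}|=(-f)_++\ln(1-e^{-|f|}).
$$

It remains to show that the last term integrates to $O(\ln L)$.

Let $y_1=2te^g$. For $y\ge y_1$ we have $f\ge L\ln(2y/y_1)$, so this range contributes $O(1)$.

Both $\mu$ and the levels are $O(L)$. Hence on $(0,y_1)$,

$$
f'(y)=\sum_\alpha\frac{y}{y^2+(\mu-\epsilon^u_\alpha)^2}\ge\frac y{O(L^2)} .
$$

It follows that $|f(y)|\ge|y^2-y_0^2|/O(L^2)$, where $y_0$ is the zero of $f$, or $y_0=0$ if there is none. The inequality $-\ln(1-e^{-x})\le\ln(1+1/x)$ completes the proof. ∎

## IV. Effect of the interaction

### A. World lines and winding numbers

Since $M$ is odd, a hop across the bond $(L,1)$ carries no fermion sign. For real $g$, the operator $\hat h_{u,g}$ is therefore irreducible with nonpositive off-diagonal entries in the occupation basis. By the Perron-Frobenius theorem, $e_u(g)$ is an eigenvalue with positive left and right eigenvectors $\ell$ and $r$. We normalize them by $\langle\ell,r\rangle=1$ and put

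$$
m_j=\langle\ell,n_jr\rangle\in[0,1].
$$

Transposition shows that $e_u(g)$ and $m_j$ are even in $g$.

A history $\xi$ of one spin species on the time interval $[0,T]$ has the positive weight

$$
\mathcal P(d\xi)=t^{\#\text{hops}}\exp\Big[-\int\sum_jV_jn_j(\tau)\,d\tau\Big]\prod d\tau_{\rm hop}.
$$

Let $X(\xi)$ be the number of forward hops minus the number of backward hops. In a piecewise constant potential $0\le v_j(\tau)\le U$, the imaginary-time propagator from configuration $x$ to configuration $x'$ is

$$
K^g_v(x',x)=\int_{x\to x'}\mathcal P(d\xi)\,\exp\Big[gX-\int\sum_jv_jn_j\,d\tau\Big].
$$

For given endpoints, $X$ takes values in a set $X_0+L\mathbb Z$. Let $q_k>0$ be the fraction of $K_v^0(x',x)$ that comes from $X=X_0+kL$.

**Lemma 3.** *The winding distribution is log-concave: $q_k^2\ge q_{k-1}q_{k+1}$.*

*Proof.* We use the standard minimum-maximum argument for height functions. Describe a configuration by heights $\beta\in\mathbb Z^L$ on the bonds, with

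$$
n_j=\beta_j-\beta_{j-1}\in\{0,1\},\qquad\beta_0=\beta_L-M .
$$

A forward hop across bond $j$ lowers $\beta_j$ by one, and a backward hop raises it by one. Let $\mathcal K(\beta',\beta)$ be the propagator between heights at $g=0$. It is unchanged when $\mathbf 1=(1,\dots,1)$ is added to both arguments. Adding $\mathbf 1$ to $\beta'$ alone changes $X$ by $-L$.

The allowed heights are closed under the componentwise maximum $\vee$ and minimum $\wedge$. A function $f\ge0$ on such a set is called log-supermodular if $f(a)f(b)\le f(a\vee b)f(a\wedge b)$. This property is preserved by products and limits. By the four functions theorem, it is also preserved by summation over some of the variables [14].

In a Trotter product for $\mathcal K$ with time step $\Delta\tau<1/t$, there are two kinds of factor.

- A potential factor is diagonal and is the exponential of a linear function of $\beta$.
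- The hopping factor for bond $j$ fixes all other heights. It gives the weights $(t\Delta\tau,1,t\Delta\tau)$ to $\beta'_j-\beta_j=-1,0,1$, and these form a log-concave sequence.

Both kinds are log-supermodular in $(\beta',\beta)$, and hence so is $\mathcal K$. Therefore

$$
\mathcal K(\beta'+\mathbf 1,\beta)\,\mathcal K(\beta',\beta+\mathbf 1)\le\mathcal K(\beta'+\mathbf 1,\beta+\mathbf 1)\,\mathcal K(\beta',\beta).
$$

By shift invariance, this is the claim. ∎

From now on we set $T=L^2$.

**Lemma 4.** *For fixed $g>0$, uniformly in $x$, $x'$ and $v$,*

$$
\ln K_v^{\pm g}(x',x)\ge-Te_u(g)-\int_0^T\sum_j(v_j-u_j)\,m_j\,d\tau-O(L^2\ln L). \tag{14}
$$

*Proof.* Any two configurations are connected by at most $L^2$ hops. All entries of a propagator over unit time therefore lie between $e^{-B}$ and $e^B$, with $B=O(L^2\ln L)$.

The eigenvalue equations then give $\max r/\min r\le e^{2B}$, and the same for $\ell$. Hence $\max\ell\cdot\max r\le e^{4B}$. Splitting off the first and last unit of time, we find

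$$
K^g_v(x',x)\ge e^{-6B}\langle\ell,\tilde K r\rangle,
$$

where $\tilde K$ is the propagator over $[1,T-1]$.

For $v=u$, the histories contributing to $\langle\ell,\tilde Kr\rangle$ have total weight $e^{-(T-2)e_u(g)}$ and mean occupation $m_j$ at every time. Jensen's inequality for the additional factor $\exp[-\int\sum_j(v_j-u_j)n_j\,d\tau]$ gives Eq. (14). The same argument applies to $-g$. ∎

### B. Accuracy of the Hartree energy

We shall need an auxiliary system with two copies, labelled 1 and 2, of the up spins. Each of its three species has $M$ particles, and

$$
H_3=\sum_{s=1,2,\downarrow}\hat h^{(s)}_{0,0}+U\sum_j\big[(n_{j1}+n_{j2})\,n_{j\downarrow}-m_j(n_{j\downarrow}-\bar n_j)\big].
$$

Known bounds for the clean Hubbard model give a Hartree-Fock error of order $U^{4/3}$ per site [15]. That accuracy would not suffice here, so we prove a sharper estimate.

**Lemma 5.** *There is an absolute constant $C_0\ge1$ such that, for $U\le W/e$ and any $m_j\in[0,1]$, the lowest eigenvalue of $H_3$ satisfies*

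$$
E^{(3)}\ge3e_0(0)+2U\sum_j\bar n_j^2-\eta L-o(L),\qquad \eta=C_0U^2\lambda/W. \tag{15}
$$

*Proof.* For each species, let $d_\alpha$ annihilate a particle in level $\alpha$ if $\epsilon_\alpha\ge E_F$, and a hole otherwise. The number of levels below $E_F$ is $M+o(L)$. The free part of $H_3$ is therefore $3e_0(0)+o(L)+\mathcal N$, where

$$
\mathcal N=\sum_{s,\alpha}|\epsilon_\alpha-E_F|\,d^\dagger_{s\alpha}d_{s\alpha}.
$$

Write $c_j=a_j+b_j^\dagger$. Here $a_j$ and $b_j$ are the sums of $\varphi_\alpha(j)d_\alpha$ over particle and hole levels, and the $\varphi_\alpha$ are real eigenfunctions. Then

$$
\delta n_j=n_j-\bar n_j=a_j^\dagger a_j-b_j^\dagger b_j+a_j^\dagger b_j^\dagger+b_ja_j .
$$

The interaction equals $2U\sum_j\bar n_j^2$ plus

$$
U\sum_j\big[\bar n_j(\delta n_{j1}+\delta n_{j2})+(2\bar n_j-m_j)\,\delta n_{j\downarrow}+(\delta n_{j1}+\delta n_{j2})\,\delta n_{j\downarrow}\big]. \tag{16}
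$$

This is a sum of at most 44 terms of the form $U\sum_j\alpha_jO_j$. In each, $|\alpha_j|\le2$ and $O_j$ is a normal-ordered monomial of degree two or four.

We divide the levels into energy shells. Put $s_k=2^kU$ for $0\le k\le K$, where $K$ is the least integer with $s_K\ge W$, and put $s_{K+1}=\infty$. Let $O_j^k$ be $O_j$ with every factor restricted to the levels $|\epsilon_\alpha-E_F|\le s_k$. A restricted factor has squared norm at most

$$
\nu_j^k=\sum_{|\epsilon_\alpha-E_F|\le s_k}\varphi_\alpha(j)^2\le1 .
$$

Since $\rho\le1/W$, for large $L$ we have

$$
\sum_j\nu_j^0\le3UL/W,\qquad \sum_j\nu^k_j\le6s_{k-1}L/W\quad(1\le k\le K+1).
$$

In particular, $\sum_j\|O_j^0\|\le3UL/W$.

The difference $O_j^k-O_j^{k-1}$ is a sum of at most four monomials. In each of them, one factor belongs to the shell $s_{k-1}<|\epsilon_\alpha-E_F|\le s_k$, and the others contain only levels up to $s_k$.

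By normal ordering, the shell factor can be moved, up to a sign, to the far right if it annihilates and to the far left if it creates. In a normalized state $\psi$, the expectation of the monomial is thus at most $\|f_j\psi\|(\nu_j^k)^{1/2}$ in modulus, where $f_j$ is the shell annihilator.

Orthonormality of the $\varphi_\alpha$ gives $\sum_j\|f_j\psi\|^2\le\mathcal N_k/s_{k-1}$. Here $\mathcal N_k$ is the contribution of the shell to $\langle\mathcal N\rangle$. By the Cauchy-Schwarz inequality, the sum over $j$ is at most $(6L\mathcal N_k/W)^{1/2}$.

Summing over the $K+1\le4\lambda$ shells, we bound the modulus of the expectation of Eq. (16) by

$$
CU\Big[UL/W+\big(\lambda L\langle\mathcal N\rangle/W\big)^{1/2}\Big]\le\langle\mathcal N\rangle+C_0U^2\lambda L/W .
$$

This proves Eq. (15). ∎

### C. From imaginary to real flux

We now choose the static potential to be the Hartree potential of the free ground state, $u_j=U\bar n_j$.

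**Proposition 6.** *Let $U\le W/e$ and $g>0$, and suppose that*

$$
\liminf_{L\to\infty}\,[e_u(0)-e_u(g)]/L>\eta. \tag{17}
$$

*Then there is $c_*>0$ such that, for all large $L$ and all fluxes,*

$$
\Delta E_U\ge c_*L^{-5}e^{-gL}\max_\sigma\sin^2(\Phi_\sigma/2).
$$

*Proof.* By symmetry it suffices to treat $\sigma=\uparrow$. Let $\Psi$ be a normalized ground state at the given flux, with energy $E_\Phi$. Let $F=|\Psi|$ be its modulus in the occupation basis.

A down-spin history $\xi$ produces the potential $v_j(\tau)=Un_{j\downarrow}(\tau)$ for the up spins. We define a probability measure on $\xi$ and the up-spin endpoints $x,x'$ by

$$
Q=Z^{-1}F(x',\xi_T)\,F(x,\xi_0)\,K_v^0(x',x)\,\mathcal P(d\xi),\qquad Z=\langle F,e^{-TH(0,0)}F\rangle .
$$

For each triple $(\xi,x,x')$, let $p_k=\sum_lq_lq_{l+k}$ be the distribution of the difference of two independent winding numbers. It is symmetric. It is also log-concave, being a convolution of the log-concave sequences of Lemma 3.

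*Step 1: the energy shift is bounded below by $p_1$.* Put $\chi=K_v^{i\Phi_\uparrow/L}/K_v^0$. Expand $\langle\Psi,e^{-TH}\Psi\rangle$ in histories, integrate over the up spins, and take absolute values. This gives

$$
e^{-TE_\Phi}\le Z\,\langle|\chi|\rangle_Q\le Z\le e^{-TE_U(0,0)}. \tag{18}
$$

Moreover,

$$
1-|\chi|^2=\sum_kp_k(1-\cos k\Phi_\uparrow)\ge4p_1\sin^2(\Phi_\uparrow/2).
$$

Therefore

$$
T\,\Delta E_U\ge\langle1-|\chi|\rangle_Q\ge2\langle p_1\rangle_Q\sin^2(\Phi_\uparrow/2). \tag{19}
$$

*Step 2: the imaginary-flux response is extensive.* Define

$$
Y=\ln\frac{K_v^gK_v^{-g}}{(K_v^0)^2}=\ln\sum_kp_ke^{gLk},\qquad S=\int_0^T\sum_j(v_j-u_j)\,m_j\,d\tau .
$$

Lemma 4 gives

$$
\tfrac12\langle Y\rangle_Q\ge-Te_u(g)-\langle\ln K_v^0+S\rangle_Q-O(L^2\ln L).
$$

The average $\langle K_v^0e^S\rangle_Q$ contains the square of the up-spin propagator, so it is a matrix element of $e^{-TH_3}$. Explicitly,

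$$
\langle K_v^0e^S\rangle_Q=Z^{-1}\langle\tilde F,e^{-TH_3}\tilde F\rangle,\qquad\tilde F(x_1,x_2,x_\downarrow)=\delta_{x_1x_2}F(x_1,x_\downarrow).
$$

Since $\|\tilde F\|=1$, Jensen's inequality and Eq. (18) yield

$$
\langle\ln K_v^0+S\rangle_Q\le T\,(E_\Phi-E^{(3)}).
$$

Gauging the flux onto one bond shows that $E_\Phi\le E_U(0,0)+4t$. Using the free Slater determinant as a trial state then gives

$$
E_\Phi\le2e_0(0)+U\sum_j\bar n_j^2+o(L),\qquad e_u(0)\le e_0(0)+U\sum_j\bar n_j^2+o(L).
$$

Together with Lemma 5, these imply $E_\Phi-E^{(3)}\le-e_u(0)+\eta L+o(L)$. We conclude that

$$
\langle Y\rangle_Q\ge2T\,[e_u(0)-e_u(g)-\eta L-o(L)]. \tag{20}
$$

By Eq. (17), the right side is at least a positive constant times $L^3$.

*Step 3: an extensive response forces single windings.* The unit-time bounds give $K_v^{\pm g}\le e^{O(TL)}$. A history with at most $L^2$ hops gives $K_v^0\ge e^{-O(TL)}$. Hence $Y\le O(L^3)$ for every triple. In view of Eq. (20), the event $Y>\ln2$ has a $Q$-probability bounded away from zero.

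The same bound on $Y$ gives $\sum_{|k|\ge L^3}p_k\le2e^{Y-gL^4}\le1/2$ for large $L$. As $p_0$ is the largest term, $p_0\ge1/(4L^3)$.

By log-concavity, $p_k\le(p_1/p_0)^k$ for $k\ge1$. If $p_1/p_0\le e^{-gL}/2$, this implies $\sum_kp_ke^{gLk}\le2$. On the event $Y>\ln2$ we must therefore have

$$
p_1\ge e^{-gL}/(8L^3).
$$

Inserting this in Eq. (19) proves the proposition. ∎

### D. The screened decay rate

*Proof of part (b).* We verify Eq. (17) for $g>\max\{\Gamma(U),0\}$. Set

$$
\omega=4\sqrt{\eta W/\theta}=4U\sqrt{C_0\lambda/\theta}.
$$

If $c$ is small enough, the condition $U\le c\,\theta W$ ensures $U\le W/e$ and $4U\le\omega\le W$. We apply Lemma 2 and distinguish two cases. In each we keep only one of the two nonnegative terms in Eq. (13).

*Case $|\mu-E_F|\ge\omega$.* Consider the levels $\epsilon_\alpha$ within $\omega/4$ of $E_F$, on the same side as $\mu$. There are at least $\theta\omega L/(4W)-o(L)$ of them. The potential $u$ shifts each by at most $U\le\omega/4$. All but $o(L)$ of them therefore contribute at least $\omega/2$ to $R$, and

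$$
R\ge\frac{\theta\omega^2L}{8W}-o(L)=2\eta L-o(L).
$$

*Case $|\mu-E_F|<\omega$.* For any matrix $\mathsf A$,

$$
\ln|\det(1-\mathsf A)|\le-\operatorname{Re}\operatorname{Tr}\mathsf A+\tfrac12\operatorname{Tr}\mathsf A^\dagger\mathsf A .
$$

We take $\mathsf A=(z-h_L)^{-1}u$, with $z=\mu+iy$ and $\omega\le y\le2\omega$. By Eq. (11) and $\rho\le1/W$, uniformly in such $z$,

$$
\frac1L\ln|P_u(z)|\le\ln t+\gamma(z)-UA(z)+\frac{\pi U^2}{2Wy}+o(1).
$$

Now use Eq. (10), Lemma 1, and $\kappa U\ln(\omega/U)\le\omega/W$. The right side is then at most

$$
\ln t+\gamma-\kappa U\lambda+C_1\omega/W+o(1),
$$

with $C_1$ absolute. Since $\ln\delta_g=L(\ln t+g)+o(1)$, the range $\omega\le y\le2\omega$ in Eq. (13) gives

$$
\frac{e_u(0)-e_u(g)}L\ge\frac\omega\pi\Big[g-\gamma+\kappa U\lambda-\frac{C_1\omega}W\Big]-o(1).
$$

We have $\pi\eta/\omega=\pi\theta\omega/(16W)<\omega/W$. The main term on the right therefore exceeds $\eta$ as soon as

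$$
g>\gamma-\kappa U\lambda+(C_1+1)\,\omega/W .
$$

This is the condition $g>\Gamma(U)$, with $C=4(C_1+1)\sqrt{C_0}$ in Eq. (4).

Thus Eq. (17) holds and Proposition 6 applies. Using it with a slightly smaller $g$ absorbs the factor $c_*L^{-5}$ and proves Eq. (5). ∎

### E. Enhancement of the charge and spin currents

*Proof of the corollary.* For small $U$ we have $\max\{\Gamma(U),0\}<\gamma-\kappa U\lambda/2$. Choose $g>\max\{\Gamma(U),0\}$ and $g'<\gamma$ with $g'-g>\kappa U\lambda/2$.

The zero-flux ground state is nondegenerate, so $E_U$ is smooth there. Equation (5) then gives

$$
D_r(U)\ge Le^{-gL}/16,\qquad\sup|J_r|\ge Le^{-gL}/(2\pi).
$$

For the free ring, Eq. (3) bounds both quantities above by $2Le^{-g'L}$. It also gives $\Delta E_0\le4e^{-g'L}\max_\sigma\sin^2(\Phi_\sigma/2)$. The three comparisons follow.

It remains to prove the uniformity as $t\to0$. The conditional mean of $|G_j|^{1/2}$, given $V_{j+1},V_{j+2},\dots$, is at most $CW^{-1/2}$. Equation (7) therefore gives, uniformly in $E$,

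$$
\mathbb E\,(1/w-1)^{1/4}\le2\sum_{j\ge1}\big(C\sqrt{t/W}\big)^j\to0 .
$$

In the same way $V^*(E)-E\to0$ in probability. The Fermi energy tends to the $n/2$ quantile $\bar E$ of $p$, and hence $\kappa\to p(\bar E)>0$.

By Eq. (8), $\theta$ stays bounded away from zero. By the Thouless formula, $\gamma\ge\ln(W/t)-C$. All the smallness conditions on $U$ can thus be met independently of $t$. ∎

## V. Conclusions

We have shown that weak repulsion enhances the charge and spin currents of the disordered Hubbard ring at every filling and every disorder strength. Almost every sample has a finite length beyond which the interacting currents exceed the free ones. This establishes, for small $U$, the enhancement beyond a crossover length predicted in Ref. [4].

The enhancement changes the decay rate itself. If $\gamma_r(U)=\limsup_{L\to\infty}[-L^{-1}\ln D_r(U)]$, then

$$
\gamma_r(U)\le\gamma_r(0)-\kappa U\ln(W/U)+O\big(U\sqrt{\ln(W/U)}\big)\qquad(U\to0^+).
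$$

The inverse localization length defined by either stiffness therefore leaves its free value with infinite negative slope.

At strong disorder the result includes $U\gg t$. A large ratio $U/t$ thus does not by itself suppress the spin current. This does not conflict with the suppression reported in Ref. [4], which was obtained at weak disorder.

Several questions remain open. Our estimate for the interacting ring is one-sided, so we have not shown that the coefficient $\kappa$ is sharp. At weak disorder $\kappa$ is small, and the proof then requires a very small $U$. We have not estimated the crossover length. Finally, the suppression expected for attractive interactions would require an upper bound on the stiffness, which the present method does not give.
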